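\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\AG}{\mathbf{A}_{\Gamma}}
\newcommand{\HG}{\mathcal{H}_{\Gamma}}
\newcommand{\oG}{\omega_{\Gamma}}
\newcommand{\Amb}{\mathfrak{A}(\mathbf{A},\Gamma)}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\RG}{\mathcal{R}(\Gamma)}
\newcommand{\C}{\mathbb{C}}
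\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Simplicity and selflessness of graph products]{Simplicity and selflessness of graph product C$^{\ast}$-algebras: a complete characterization}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine exactly when a reduced graph product of unital C$^{\ast}$-algebras over a graph with connected complement is simple. The vertex algebras and their GNS-faithful states are arbitrary, and the answer involves only the growth series of the associated right-angled Coxeter group and two numbers attached to each vertex. We also prove that simplicity implies complete selflessness. Consequently, a simple graph product of this kind is either purely infinite, or has a unique trace, strict comparison and stable rank one. The results apply in particular to all reduced free products.
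\end{abstract}

\maketitle

\section*{Introduction}

The question of when a reduced free product of C$^{\ast}$-algebras is simple goes back to the papers of Avitzour \cite{Avitzour} and Voiculescu \cite{Voiculescu} in which the construction first appeared. Avitzour gave a sufficient condition in terms of unitaries of state zero. Dykema \cite{Dykema} gave further conditions, settled the case of finite-dimensional abelian factors, and conjectured a criterion for finite-dimensional factors with faithful states; for traces, this case was settled by Ivanov \cite{Ivanov}. For non-tracial states, pure infiniteness was established for particular families, see for instance \cite{DykemaRordam, ChodaDykema}.

Reduced graph products \cite{CaspersFima} interpolate between free and tensor products. The input is a simplicial graph $\Gamma$ and a family $\mathbf{A}=(A_v)_{v\in V\Gamma}$ of unital C$^{\ast}$-algebras with GNS-faithful states $\omega_v$. The output is a C$^{\ast}$-algebra $\AG$ on a Fock space $\HG$, with a vacuum state $\oG$. Extending his work on right-angled Hecke C$^{\ast}$-algebras \cite{KlisseHecke}, Klisse \cite{Klisse} embedded $\AG$ into an ambient algebra $\Amb$ with a distinguished ideal $\mathfrak{I}(\mathbf{A},\Gamma)$ and obtained the following criterion \cite[Theorem E]{Klisse}. Suppose that $\Gamma$ has at least three vertices and connected complement, and that there are $a_v\in\ker(\omega_v)$ with $a_va_v^{\ast}\geq t_v\,\omega_v(a_v^{\ast}a_v)1>0$, where $(t_v)_v$ lies outside the closed region of convergence of the growth series of the Coxeter group $W_\Gamma$. Then $\AG$ is simple precisely when it meets $\mathfrak{I}(\mathbf{A},\Gamma)$ trivially. He verified the last condition for finite-dimensional algebras with faithful states, and when the $a_v$ are unitaries in the centralizers.

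Later work has concentrated on Robert's notion of \emph{selflessness} \cite{Robert} and Ozawa's \emph{complete selflessness} \cite{Ozawa}, which are much stronger than simplicity. After results under rapid decay hypotheses \cite{HKR}, Flores, Klisse, \'O~Cobhthaigh and Pagliero \cite{FKOP} proved complete selflessness for free products satisfying Avitzour's condition, and for graph products as above in which every vertex has a unitary of state zero in its centralizer; see also \cite{GKPT}. Klisse and Pagliero \cite{KlissePagliero} treated free products in which one centralizer contains a Haar unitary, and showed that the Hecke C$^{\ast}$-algebras of $(\mathbb{Z}/2\mathbb{Z})^{\star n}$, $n\geq 3$, are completely selfless whenever they are simple. Tracial free products of nuclear algebras are studied from the viewpoint of classification in \cite{ELN}.

In this article we remove the hypotheses on the vertex algebras from these simplicity and selflessness criteria. Represent $A_v$ on its GNS space $\cH_v$. By an \emph{atom} we mean a minimal central projection $z\in A_v''$ such that $A_v'z$ is finite-dimensional. Then $A_v''z$ is a type I factor, and the restriction of $\omega_v$ to it has a density of finite rank. If $\mu_1,\dots,\mu_m$ are the non-zero eigenvalues of this (unnormalized) density, we put
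\[
\kappa(z):=\mu_1^{-1}+\dots+\mu_m^{-1}-1 .
\]
Call $z$ \emph{faithful} if $A_v''z\cong M_m(\C)$, and \emph{compact} if $A_v''z\cap\cK(\cH_v)\subseteq A_v$. With the convention $\min\emptyset=\infty$, define
\[
q_v:=\min\{\kappa(z)\mid z\text{ a faithful atom}\},\qquad r_v:=\min\{\kappa(z)\mid z\text{ a compact atom}\},
\]
and write $q:=(q_v)_v$, $r:=(r_v)_v$. Let $\RG$ be the set of $t\in[0,\infty)^{V\Gamma}$ at which the growth series $\sum_{\mathbf{w}\in W_\Gamma}t_{\mathbf{w}}$ converges. Tuples with an infinite entry belong neither to $\RG$ nor to its closure $\overline{\RG}$.

\begin{introtheorem}[Theorem \ref{Main}]\label{IntroMain}
Let $\Gamma$ be a finite simplicial graph with $\#V\Gamma\geq2$ and connected complement, and let $A_v\neq\C$, $v\in V\Gamma$, be unital C$^{\ast}$-algebras with GNS-faithful states $\omega_v$. The following are equivalent:
\begin{enumerate}
\item $(\AG,\oG)$ is completely selfless.
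\item $\AG$ is simple.
\item $\AG$ has no non-zero finite-dimensional representation, and $\AG\cap\cK(\HG)=0$.
\item $q\notin\overline{\RG}$, and $r\notin\RG$.
\end{enumerate}
If all $\omega_v$ are faithful, the second condition in \textup{(3)} and in \textup{(4)} can be omitted.
\end{introtheorem}

Vertices with $A_v=\C$ can be deleted, and a general graph product is the minimal tensor product of the graph products over the components of $\Gamma^c$. Hence Theorem \ref{IntroMain} decides simplicity over every finite graph, up to the simplicity of those $A_v$ which split off as tensor factors. Infinite graphs are treated in Theorem \ref{Infinite}. For the free product of two algebras with faithful states, condition (4) reads $q_1q_2>1$. In finite dimensions this is the criterion in \cite[Conjecture 7.3]{Dykema}.

\begin{introcorollary}[Corollary \ref{Dichotomy}]
In the setting of Theorem \ref{IntroMain}, suppose that $\AG$ is simple. If all $\omega_v$ are tracial, then $\AG$ has a unique tracial state, strict comparison and stable rank one. Otherwise $\AG$ is purely infinite.
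\end{introcorollary}

The condition on $q$ alone already controls ideals and traces. It also lets us identify the maximal ideal of \cite[Theorem C]{Klisse}, which is shown there to consist of the compact operators when the vertex algebras are finite-dimensional with faithful states. We call $(\mathbf{A},\Gamma)$ \emph{dihedral} if $\Gamma$ has two vertices and both GNS spaces have dimension two.

\begin{introtheorem}[Theorems \ref{Ideals}, \ref{Traces} and \ref{Ambient}]
In the setting of Theorem \ref{IntroMain}, suppose that $(\mathbf{A},\Gamma)$ is not dihedral.
\begin{enumerate}
\item If $q\notin\overline{\RG}$, then every proper ideal of every C$^{\ast}$-algebra between $\AG$ and $\Amb$ consists of compact operators.
\item One has $q\notin\overline{\RG}$ if and only if $\AG$ has no tracial state different from $\oG$.
\item One always has $\mathfrak{I}(\mathbf{A},\Gamma)=\cK(\HG)$, and $\Amb/\cK(\HG)$ is simple and purely infinite.
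\end{enumerate}
\end{introtheorem}

As in \cite{FKOP}, selflessness is obtained from Ozawa's criterion, by splitting sums of long words into a creation and an annihilation part. The difficulty is that our words are not unitary. We use two words $u_1,u_2$ which are triangular with respect to a common projection, with isometries and co-isometries on the diagonal. The norms of their products $u_I$ then grow at most linearly, and the averages $2^{-n}\sum_{|I|=n}u_Iu_I^{\ast}$ converge \emph{in norm} to a non-zero element $h\in\AG$. When $\AG$ is simple, $h$ can take the place of the unit. For the simplicity criterion we follow the strategy of \cite{KlisseHecke, Klisse} of moving states by long words, with optimal finite families in place of the single elements $a_v$. The numbers $\sum_k\mu_k^{-1}$ occur in Dykema's conjecture, and in the classification by Charlesworth and Jekel \cite{CharlesworthJekel} of the atoms of graph product von Neumann algebras.

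\medskip

\noindent\emph{Structure}. Section 1 fixes notation and states the results we quote. Section 2 constructs the element $h$ and the approximate creation operators, and describes the ideals when $q\notin\overline{\RG}$. In Section 3 we analyze the two obstructions to simplicity and prove the theorems above.

\section{Preliminaries and Notation}

\subsection{General Notation}

Inner products are linear in the second variable, $|\eta\rangle\langle\eta|$ is the operator $\zeta\mapsto\langle\eta,\zeta\rangle\eta$, and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. For a projection $p$ we write $p^\perp=1-p$. Ideals are closed and two-sided. A positive element $a$ of a unital C$^{\ast}$-algebra is \emph{full} if it lies in no proper ideal; equivalently, $\sum_jb_j^{\ast}ab_j=1$ for finitely many elements $b_j$. A unital C$^{\ast}$-algebra other than $\C$ is simple and purely infinite if and only if for every non-zero positive $a$ there is $x$ with $x^{\ast}ax=1$.

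\subsection{Graphs and Coxeter Groups}

Graphs are undirected and simplicial, and finite except in Subsection \ref{subsec:Infinite}. We call $\Gamma$ \emph{irreducible} if it has at least two vertices and its complement $\Gamma^c$ is connected. The group $W_\Gamma$ is generated by involutions $s\in V\Gamma$, where $s$ and $s'$ commute if $(s,s')\in E\Gamma$. We denote word length by $|\cdot|$ and call $\mathbf{x}$ a \emph{prefix} of $\mathbf{w}$, written $\mathbf{x}\leq\mathbf{w}$, if $|\mathbf{x}^{-1}\mathbf{w}|=|\mathbf{w}|-|\mathbf{x}|$. For $t\in[0,\infty)^{V\Gamma}$ and a reduced word $\mathbf{w}=s_1\cdots s_n$, put $t_{\mathbf{w}}:=t_{s_1}\cdots t_{s_n}$, and let
\[
\Gamma(t):=\sum_{\mathbf{w}\in W_\Gamma}t_{\mathbf{w}},\qquad\RG:=\{t\in[0,\infty)^{V\Gamma}\mid\Gamma(t)<\infty\}.
\]

We use the standard description of reduced words by heaps \cite{Viennot}. Order the positions of a reduced word $\mathbf{w}=s_1\cdots s_n$ by the transitive closure of the relation ``$i<j$ and $(s_i,s_j)\notin E\Gamma$'', and label position $i$ by $s_i$. This labelled poset depends only on the group element. Positions with the same label form a chain, and prefixes correspond to lower sets. Let $\In(\mathbf{w})$ and $\Fin(\mathbf{w})$ be the sets of labels of the minimal and of the maximal positions; both are cliques of $\Gamma$. Passing from $\mathbf{w}$ to $s\mathbf{w}$ deletes a minimal position if $s\in\In(\mathbf{w})$ and adds one otherwise. The order among the other positions does not change.

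By a \emph{walk} we always mean a non-empty word $s_1\cdots s_k$ with $(s_i,s_{i+1})\in E\Gamma^c$ for all $i<k$. It is reduced, and its positions form a chain. It is \emph{covering} if it contains every vertex.

\begin{lemma}\label{Words}
Let $\mathbf{x},\mathbf{u}$ be reduced words and $s\in V\Gamma$.
\begin{enumerate}
\item The concatenation $\mathbf{xu}$ is reduced if and only if $\Fin(\mathbf{x})\cap\In(\mathbf{u})=\emptyset$.
\item Two prefixes of the same element are equal if each letter occurs in both equally often. They are also equal if both have $\Fin=\{s\}$ and $s$ occurs in both equally often.
\item Let $\mathbf{g}=s_1\cdots s_k$ be a covering walk. If $\Fin(\mathbf{x})$ contains a $\Gamma^c$-neighbour of $s_1$ and $s_k\notin\In(\mathbf{u})$, then $\mathbf{xgu}$ is reduced, $\Fin(\mathbf{xg})=\{s_k\}$ and $\In(\mathbf{xgu})=\In(\mathbf{x})$.
\item If $\mathbf{x}$ contains a $\Gamma^c$-neighbour of $s$, then $\Fin(s\mathbf{x})=\Fin(\mathbf{x})$. If moreover $\mathbf{xu}$ is reduced, then $s\in\In(\mathbf{xu})$ if and only if $s\in\In(\mathbf{x})$.
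\end{enumerate}
\end{lemma}

\begin{proof}
A word fails to be reduced exactly when two equal letters are separated only by letters commuting with them; this gives (1). A lower set meets the chain of positions labelled $s$ in an initial segment, and a lower set with a unique maximal element is determined by that element; this gives (2).

In (3), the clique $\Fin(\mathbf{x})$ does not contain $s_1$, so $\mathbf{xg}$ is reduced. The chain $\mathbf{g}$ carries every label, so all positions of $\mathbf{x}$ lie below its top. Thus $\Fin(\mathbf{xg})=\{s_k\}$ and $\mathbf{xgu}$ is reduced. Likewise all positions of $\mathbf{u}$ lie above the bottom of the chain, which lies above a position of $\mathbf{x}$.

In (4), every position labelled $s$ is comparable with the position of the neighbour. So a minimal position labelled $s$ is not maximal, and a position of $\mathbf{u}$ labelled $s$ is not minimal in $\mathbf{xu}$.
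\end{proof}

\subsection{Graph Products of C$^{\ast}$-Algebras}

We recall the construction of \cite{CaspersFima}, in the notation of \cite{Klisse}. Throughout, $A_s\neq\C$ is a unital C$^{\ast}$-algebra for each $s\in V\Gamma$, acting faithfully on the GNS space $(\cH_s,\xi_s)$ of a state $\omega_s$. Put $A_s^\circ:=\ker(\omega_s)$ and $\cH_s^\circ:=\cH_s\ominus\C\xi_s$. For a reduced word $\mathbf{w}=s_1\cdots s_n$ let $\cH_{\mathbf{w}}^\circ:=\cH_{s_1}^\circ\otimes\dots\otimes\cH_{s_n}^\circ$, with one tensor leg for each position, and let
\[
\HG:=\bigoplus_{\mathbf{w}\in W_\Gamma}\cH_{\mathbf{w}}^\circ,\qquad\cH_e^\circ:=\C\Omega.
\]
Write $p_{\mathbf{w}}$ for the projection onto $\cH_{\mathbf{w}}^\circ$ and $Q_{\mathbf{x}}:=\sum_{\mathbf{w}\geq\mathbf{x}}p_{\mathbf{w}}$. Then $Q_sQ_{s'}=0$ for $(s,s')\in E\Gamma^c$.

The natural identification $\HG\cong\cH_s\otimes Q_s^\perp\HG$ defines a representation $\lambda_s(a):=a\otimes1$ of $\cB(\cH_s)$, with $\lambda_s(|\xi_s\rangle\langle\xi_s|)=Q_s^\perp$. We usually suppress $\lambda_s$. The \emph{graph product} $\AG$ is generated by the algebras $\lambda_s(A_s)$, and $\oG$ is the vector state of the cyclic vector $\Omega$. Klisse's algebra $\Amb$ is generated by $\AG$ and the projections $Q_s$. A \emph{reduced operator of type} $\mathbf{w}=s_1\cdots s_n$ is a product $b=a_1\cdots a_n$ with $a_i\in A_{s_i}^\circ$; it satisfies $b\Omega=a_1\xi_{s_1}\otimes\dots\otimes a_n\xi_{s_n}$.

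We need three standard facts from \cite{CaspersFima}. The state $\oG$ is tracial if and only if all $\omega_s$ are. Compression to $\cH_s=\C\Omega\oplus\cH_s^\circ$ maps $\AG$ onto $A_s$. Finally, if $\rho_s$ is the right-handed analogue of $\lambda_s$, then $\rho_s(A_s')$ commutes with $\AG$.

If $\Fin(\mathbf{x})=\{s\}$, then by Lemma \ref{Words}(1) concatenation embeds $\cH_{\mathbf{x}}^\circ\otimes Q_s^\perp\HG$ isometrically into $Q_{\mathbf{x}}\HG$. For $\eta\in\cH_{\mathbf{x}}^\circ$ define the \emph{creation operator} $\ell(\eta)\zeta:=\eta\otimes Q_s^\perp\zeta$. For every reduced operator $b$ of type $\mathbf{x}$ we have
\begin{equation}\label{eq:Creation}
\ell(\eta)^{\ast}\ell(\eta)=\|\eta\|^2Q_s^\perp,\qquad bQ_s^\perp=\ell(b\Omega).
\end{equation}

\subsection{Atoms}\label{subsec:Atoms}

Let $z\in A_s''$ be an atom, as defined in the introduction. We can write
\[
z\cH_s=L\otimes\C^m,\qquad A_s''z=\cB(L)\otimes1,\qquad z\xi_s=\sum_{k=1}^m\mu_k^{1/2}e_k\otimes f_k,
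\]
with $(e_k)$ orthonormal in $L$ and $(f_k)$ an orthonormal basis of $\C^m$. All $\mu_k$ are positive because $\xi_s$ is cyclic, and $\kappa(z)=\sum_k\mu_k^{-1}-1$. We denote the associated matrix units by $e_{jk}$ and $f_{jk}$. The atom is faithful if $\dim L=m$, and compact if $\cK(L)\otimes1\subseteq A_s$. By the structure theory of C$^{\ast}$-algebras of compact operators, $A_s\cap\cK(\cH_s)$ is the $c_0$-sum of the algebras $\cK(L)\otimes1$ over the compact atoms.

We have $1+\kappa(z)\geq m^2\|z\xi_s\|^{-2}$, and $\sum_z\|z\xi_s\|^2\leq1$. So the minima defining $q_s$ and $r_s$ are attained whenever atoms of the relevant kind exist. Also $q_s>0$, since $A_s\neq\C$. If $\omega_s$ is faithful, then every compact atom is faithful, and so $r_s\geq q_s$.

\subsection{Selflessness}

Let $A$ be a unital C$^{\ast}$-algebra acting faithfully on the GNS space $(\cH,\xi)$ of a state $\omega$. The pair $(A,\omega)$ is \emph{selfless} if $A\neq\C$ and the diagonal embedding of $A$ into some ultrapower $A^{\mathcal{U}}$ extends to a state-preserving embedding of $(A,\omega)\star(A,\omega)$. It is \emph{completely selfless} if the extension can be chosen to induce $\ast$-homomorphisms $(A\star A)\otimes_{\min}C\to(A\otimes_{\min}C)^{\mathcal{U}}$ for all C$^{\ast}$-algebras $C$. We use these notions only through the following results.

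\begin{theorem}\label{Quoted}
Let $(A,\omega)$ be as above.
\begin{enumerate}
\item \textup{\cite[Theorem 3.1]{Robert}} If $(A,\omega)$ is selfless, then $A$ is simple. If in addition $\omega$ is tracial, then it is the only tracial state, and $A$ has strict comparison and stable rank one.
\item \textup{\cite[Theorem 3]{Ozawa}} If $A$ is simple and purely infinite, then $(A,\omega)$ is completely selfless.
\item \textup{\cite[Theorem 13]{Ozawa}} Suppose that a bounded net $(T_i)$ in $\cB(\cH)$ satisfies
\[
\|T_i^{\ast}aT_i-\omega(a)1\|\to0,\qquad\|T_i^{\ast}a\xi\|\to0,\qquad\operatorname{dist}(T_i+T_i^{\ast},A)\to0
\]
for all $a\in A$. Then $(A,\omega)$ is completely selfless.
\end{enumerate}
\end{theorem}

Ozawa formulates (3) for the isometry that $(T_i)$ defines in $\cB(\cH)^{\mathcal{U}}$, where $\mathcal{U}$ is a cofinal ultrafilter; see also \cite[Theorem C]{KlissePagliero}.

\section{Main Construction}

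In this section $\Gamma$ is irreducible and $(\mathbf{A},\Gamma)$ is not dihedral. For each vertex $s$ we fix a self-adjoint $a_s\in A_s^\circ$ with $\omega_s(a_s^2)=1$, which exists because $\cH_s^\circ\neq0$.

\subsection{A Triangular Pair and Its Average}

\begin{lemma}\label{Pair}
There are $(v,w)\in E\Gamma^c$ and reduced operators $u_1,u_2$ with $\oG(u_i^{\ast}u_j)=\delta_{ij}$ and $\oG(u_iu_i^{\ast})=1$, whose types are covering walks from $w$ to $v$ containing $v$ exactly once.
\end{lemma}

\begin{proof}
If $\#V\Gamma\geq3$, let $v$ be a leaf of a spanning tree of $\Gamma^c$ and let $w$ be its neighbour in the tree. The graph $\Gamma^c\setminus\{v\}$ is connected and has an edge. It therefore contains two walks of different lengths from $w$ to $w$ which visit all its vertices. Append $v$ to both, and multiply the elements $a_s$ along the resulting walks.

Now let $V\Gamma=\{v,w\}$ with $\dim\cH_w\geq3$. It suffices to find orthonormal vectors $b_1\xi_w,b_2\xi_w$ in the real space $X:=\{b\xi_w\mid b=b^{\ast}\in A_w^\circ\}$ and to put $u_i:=b_ia_v$. If $\dim_{\mathbb{R}}X\geq3$ this is possible, since orthogonality to $a_w\xi_w$ amounts to two real linear conditions. Otherwise the density of $X+iX$ in $\cH_w^\circ$ forces $\dim_{\mathbb{R}}X=2$, $\dim\cH_w=3$ and $X\cap iX=0$. Then $a\xi_w=0$ implies $a^{\ast}\xi_w=0$ for $a\in A_w$. So the left kernel of $\omega_w$ is a two-sided ideal, and it vanishes by GNS-faithfulness. Thus $A_w$ is three-dimensional, hence commutative. The inner product is then real on $X$, and any orthonormal basis of $X$ will do.
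\end{proof}

Fix $v,w,u_1,u_2$ as in the lemma, and put
\[
Q:=Q_v,\qquad P:=Q_v^\perp,\qquad S_i:=u_iP=\ell(u_i\Omega).
\]
For $k\geq1$ let $\cF_k$ be the algebraic sum of the spaces $\cH_{\mathbf{x}}^\circ$ such that $\Fin(\mathbf{x})=\{v\}$ and $v$ occurs $k$ times in $\mathbf{x}$. Extend $\ell$ linearly to $\cF:=\sum_k\cF_k$. By \eqref{eq:Creation}, $\ell(\cF)$ lies in the norm closure of $\AG P$. For $\eta,\eta'\in\cF_k$, Lemma \ref{Words}(2) and (3) give
\begin{equation}\label{eq:Toeplitz}
\ell(\eta)^{\ast}\ell(\eta')=\langle\eta,\eta'\rangle P,\qquad\ell(\eta)S_i=\ell(\eta\otimes u_i\Omega),\qquad\eta\otimes u_i\Omega\in\cF_{k+1}.
\end{equation}
In particular $S_i^{\ast}S_j=\delta_{ij}P$. The range of $S_i$ lies in $Q_w\HG\subseteq P\HG$, so $Qu_iP=0$. Since $Q\leq Q_w^\perp$, applying \eqref{eq:Creation} to $u_i^{\ast}$ gives $Qu_iu_i^{\ast}Q=Q$. For $I=(i_1,\dots,i_n)\in\{1,2\}^n$ write $|I|:=n$, $u_I:=u_{i_1}\cdots u_{i_n}$ and $S_I:=S_{i_1}\cdots S_{i_n}$. By induction, for $|I|=|J|\geq1$,
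\begin{equation}\label{eq:Triangular}
u_IP=S_I,\qquad S_I^{\ast}S_J=\delta_{IJ}P,\qquad Qu_I=Qu_IQ,\qquad Qu_Iu_I^{\ast}Q=Q.
\end{equation}

\begin{lemma}\label{Average}
Let $C:=\max\{\|u_1\|,\|u_2\|\}$ and $n\geq1$.
\begin{enumerate}
\item $\|u_I\|\leq Cn$ whenever $|I|=n$.
\item If operators $X_I\in\cB(\HG)$ satisfy $QX_IQ=0$, then
\[
\Big\|2^{-n}\sum_{|I|=n}u_IX_Iu_I^{\ast}\Big\|\leq2Cn2^{-n/2}\max_I\|X_I\|.
\]
\item The elements $h_n:=2^{-n}\sum_{|I|=n}u_Iu_I^{\ast}$ converge in norm to a positive $h\in\AG$ with $QhQ=Q$. In particular, $h$ is not compact.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{About (1)}: We have $u_Iu_i=(u_IP)u_i+u_I(Qu_i)$ and $\|u_IP\|=\|Qu_i\|=1$. Hence $\|u_Iu_i\|\leq C+\|u_I\|$.

\emph{About (2)}: Since $X_I=PX_I+QX_IP$,
\[
\sum_Iu_IX_Iu_I^{\ast}=\sum_IS_I(X_Iu_I^{\ast})+\sum_I(u_IQX_I)S_I^{\ast}.
\]
The $S_I$ are partial isometries with orthogonal ranges. Each of the two sums therefore has norm at most $(\sum_I\|X_I\|^2\|u_I\|^2)^{1/2}$, and (1) applies.

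\emph{About (3)}: By \eqref{eq:Triangular}, $Qh_nQ=Q$ for all $n$. Applying (2) with $X_I=h_1-1$ gives $\|h_{n+1}-h_n\|\leq2Cn2^{-n/2}\|h_1-1\|$, which is summable. Finally, $Q$ has infinite rank.
\end{proof}

The next lemma is the device used by Cuntz in his proof of the simplicity of $\mathcal{O}_n$ \cite{Cuntz}. Put $g_n:=u_1^nu_2$.

\begin{lemma}\label{Marker}
If $\eta\in\cF_k$, $\eta'\in\cF_{k'}$ and $|k-k'|\leq n$, then $Pg_n^{\ast}\ell(\eta)^{\ast}\ell(\eta')g_nP=\langle\eta,\eta'\rangle P$.
\end{lemma}

\begin{proof}
For $k=k'$ this follows from \eqref{eq:Toeplitz}. By symmetry we may assume that $k'=k+j$ with $1\leq j\leq n$. Then $\ell(\eta)S_1^j\in\ell(\cF_{k'})$, so the left-hand side is a scalar multiple of $S_2^{\ast}(S_1^{\ast})^{n-j}S_1^nS_2=S_2^{\ast}S_1^jS_2=0$. The right-hand side vanishes too.
\end{proof}

\subsection{Approximate Creation Operators}

Let $d$ be a reduced operator whose type is a walk from $w$ to $w$; the one-letter walk is allowed. Then $d^{\ast}$ is of the same kind. From \eqref{eq:Creation} and $Q\leq Q_w^\perp$ we get
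\begin{equation}\label{eq:Middle}
QdQ=0,\qquad Qd^{\ast}dQ=\oG(d^{\ast}d)Q.
\end{equation}
Fix $m\geq1$. For $n$ with $2^n\geq m^2$, consider the indices $\alpha=(j,k,I,J)$ with $1\leq j,k\leq m$ and $I,J\in\{1,2\}^n$, and choose an injective map $\alpha\mapsto M(\alpha)\in\{1,2\}^{3n}$. Put $\bar\alpha:=(k,j,J,I)$ and $y_\alpha:=u_Ig_nu_{M(\alpha)}$, and define
\[
x_n^{jk}(d):=2^{-n}\sum_{I,J}y_\alpha\,d\,y_{\bar\alpha}^{\ast}\in\AG,\qquad T_n^{jk}(d):=2^{-n}\sum_{I,J}y_\alpha\,dQ\,y_{\bar\alpha}^{\ast}\in\Amb.
\]
The vectors $u_I\Omega$ have norm one, so $\phi_n(a):=2^{-n}\sum_{|I|=n}\oG(u_I^{\ast}au_I)$ defines a state on $\AG$.

\begin{proposition}\label{Circular}
As $n\to\infty$, the operators $T_n^{jk}(d)$ remain bounded, and the following hold:
\begin{enumerate}
\item $\|x_n^{jk}(d)-T_n^{jk}(d)-T_n^{kj}(d^{\ast})^{\ast}\|\to0$.
\item $\|T_n^{jk}(d)^{\ast}\,a\,T_n^{j'k'}(d)-\delta_{jj'}\delta_{kk'}\,\oG(d^{\ast}d)\,\phi_n(a)h\|\to0$ for all $a\in\AG$.
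\item $T_n^{jk}(d)^{\ast}\to0$ strongly.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{About (1)}: By \eqref{eq:Middle}, $d=dQ+Qd+PdP$. The difference in question thus equals $2^{-n}\sum_{I,J}(y_\alpha P)d(y_{\bar\alpha}P)^{\ast}$. By \eqref{eq:Triangular} the $y_\alpha P$ are partial isometries with orthogonal ranges, so its norm is at most $2^{-n}\|d\|$.

\emph{About (2)}: First let $a$ be a product of $N$ elements of vertex algebras, and let $n>N$. The type of $u_I$ contains every letter at least $n$ times, and each factor of $a$ adds or deletes at most one letter. So Lemma \ref{Words}(4) can be applied $N$ times, and it gives
\[
aS_I=\ell(au_I\Omega),\qquad au_I\Omega\in\sum_{|l-n|\leq N}\cF_l.
\]
For $\alpha'=(j',k',I',J')$, Lemma \ref{Marker} now yields
\[
Py_\alpha^{\ast}ay_{\alpha'}P=\langle u_I\Omega,au_{I'}\Omega\rangle S_{M(\alpha)}^{\ast}S_{M(\alpha')}=\delta_{\alpha\alpha'}\,\oG(u_I^{\ast}au_I)P.
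\]
Together with $dQ=PdQ$ and \eqref{eq:Middle}, this shows that
\[
T_n^{jk}(d)^{\ast}aT_n^{j'k'}(d)=\delta_{jj'}\delta_{kk'}\,\oG(d^{\ast}d)\,2^{-n}\sum_I\oG(u_I^{\ast}au_I)\Big(2^{-n}\sum_Jy_{\bar\alpha}Qy_{\bar\alpha}^{\ast}\Big).
\]
We have $y_{\bar\alpha}=u_Ju_K$ for a tuple $K$ of length $4n+1$ depending on $\alpha$. Hence $y_{\bar\alpha}Qy_{\bar\alpha}^{\ast}=u_J(1+X_\alpha)u_J^{\ast}$ with $X_\alpha:=u_KQu_K^{\ast}-1$. Here $QX_\alpha Q=0$ by \eqref{eq:Triangular}, and $\|X_\alpha\|\leq1+C^2(4n+1)^2$. By Lemma \ref{Average}, the expression in parentheses is $h_n+O(n^32^{-n/2})$, uniformly in $I$. This proves (2) for the chosen $a$. The case $a=1$ gives boundedness, and (2) follows in general by linearity and density.

\emph{About (3)}: The range of $T_n^{jk}(d)$ is orthogonal to $\cH_{\mathbf{w}}^\circ$ whenever $|\mathbf{w}|<n$.
\end{proof}

\begin{theorem}\label{Regularity}
Suppose that $h$ is full in $\AG$.
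\begin{enumerate}
\item If all $\omega_s$ are tracial, then there is a sequence $(T_n)$ as in Theorem \ref{Quoted}(3). Hence $(\AG,\oG)$ is completely selfless.
\item If some $\omega_s$ is not tracial, then for every full positive $a\in\AG$ there is $x\in\AG$ with $x^{\ast}ax=1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $c_1,\dots,c_m\in\AG$ with $\sum_kc_khc_k^{\ast}=1$.

\emph{About (1)}: Take $d:=a_w$ and $T_n:=\sum_{j,k}c_jT_n^{jk}(d)c_k^{\ast}$. By Proposition \ref{Circular}, the sequence is bounded, $T_n^{\ast}\to0$ strongly, and the distance from $T_n+T_n^{\ast}$ to $\sum_{j,k}c_jx_n^{jk}(d)c_k^{\ast}\in\AG$ tends to zero. For $a\in\AG$ we also have $\|T_n^{\ast}aT_n-\sum_j\phi_n(c_j^{\ast}ac_j)1\|\to0$. Since $\oG$ is tracial,
\[
\sum_j\phi_n(c_j^{\ast}ac_j)=\oG\Big(a\sum_jc_jh_nc_j^{\ast}\Big)\longrightarrow\oG(a).
\]

\emph{About (2)}: After increasing $m$ and padding with zeros, choose $b_1,\dots,b_m\in\AG$ with $\sum_jb_j^{\ast}ab_j=1$. There is $b\in A_s$ with $\omega_s(bb^{\ast})<\omega_s(b^{\ast}b)$. Subtracting a scalar does not affect the difference of these numbers, so we may assume that $b\in A_s^\circ$ and $\omega_s(bb^{\ast})<\omega_s(b^{\ast}b)=1$. Take a walk from $w$ to $w$ which visits $s$ at least $N$ times. Let $d$ be the product along this walk, with $b$ at every visit to $s$ and $a_{s'}$ at every other vertex $s'$. Then $\oG(d^{\ast}d)=1$ and $\oG(dd^{\ast})\leq\omega_s(bb^{\ast})^N$. Fix $N$ so large that
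\[
\delta:=\big(\|a\|\,\|h\|\,\oG(dd^{\ast})\big)^{1/2}\sum_{j,k}\|b_j\|\|c_k\|<1.
\]
Put $x_n:=\sum_{j,k}b_jx_n^{jk}(d)c_k^{\ast}$ and $T_n:=\sum_{j,k}b_jT_n^{jk}(d)c_k^{\ast}$. Proposition \ref{Circular}(2) gives $T_n^{\ast}aT_n\to1$. Part (1) of that proposition, and part (2) applied to $d^{\ast}$, give $\limsup_n\|a^{1/2}(x_n-T_n)\|\leq\delta$. So $a^{1/2}x_n$ is bounded below for large $n$, and $x:=x_n(x_n^{\ast}ax_n)^{-1/2}\in\AG$ is as required.
\end{proof}

\subsection{Ideals}

We now bring in the numbers $q_s$. Call a finite family $(b_i)$ in $A_s^\circ$ \emph{admissible} if $\sum_i|b_i\xi_s\rangle\langle b_i\xi_s|\leq1$.

\begin{lemma}\label{Families}
For every $0<t<q_s$ there is an admissible family $(b_i)$ in $A_s^\circ$ with $\sum_ib_ib_i^{\ast}\geq t1$.
\end{lemma}

\begin{proof}
Suppose not. The sums $\sum_ib_ib_i^{\ast}$ over admissible families form a convex set. Separate it from the open convex set of self-adjoint elements with spectrum in $(t,\infty)$. This produces a state $\phi$ on $A_s$ with $\sum_i\phi(b_ib_i^{\ast})\leq t$ for all admissible families. Let $(\pi,L,\zeta)$ be its GNS triple. If $b\xi_s=0$, then every multiple of $b$ forms an admissible family, so $\pi(b)^{\ast}\zeta=0$. Thus
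\[
R(b\xi_s):=\pi(b)^{\ast}\zeta,\qquad b\in A_s,
\]
is a well-defined conjugate-linear map. It satisfies $\sum_i\|R\eta_i\|^2\leq t$ for all finite orthonormal families in $A_s^\circ\xi_s$. Hence it extends to a Hilbert--Schmidt operator on $\cH_s$ with $\|R\|_2^2\leq1+t$.

Since $R$ is compact, $\{\pi(b)\zeta\mid\|b\|\leq1\}$ is relatively compact. So the unitary group of $A_s$ has relatively compact orbits on $\pi(A_s)\zeta$, and therefore on $L$. By the Peter--Weyl theorem, $\pi$ is a direct sum of finite-dimensional irreducible representations. Both $\|R\|_2^2$ and $\|\zeta\|^2$ are additive over this sum. Passing to a suitable summand and normalizing $\zeta$, we may assume that $\pi$ is finite-dimensional and irreducible, still with $\|R\|_2^2\leq1+t$.

For $b,c\in A_s$ we have $\|\pi(b)^{\ast}\pi(c)^{\ast}\zeta\|\leq\|R\|\|c\|\|b\xi_s\|$. Hence $\|\pi(b)\|$ is bounded by a constant times $\|b\xi_s\|$. It follows that $\pi$ extends to a normal representation of $A_s''$ satisfying the same bound, and so its central support $z$ is a faithful atom. The map $R$ vanishes on $z^\perp\cH_s$. In the notation of Subsection \ref{subsec:Atoms}, the vectors $\mu_k^{-1/2}(e_{jk}\otimes1)\xi_s$ form an orthonormal basis of $z\cH_s$. Therefore
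\[
1+t\geq\|R\|_2^2=\sum_{j,k}\mu_k^{-1}\|e_{kj}\zeta\|^2=1+\kappa(z)\geq1+q_s,
\]
a contradiction.
\end{proof}

The following proposition adapts the state-moving argument of \cite{KlisseHecke, Klisse} to admissible families.

\begin{proposition}\label{State}
Suppose that $q\notin\overline{\RG}$. Let $D$ be a C$^{\ast}$-algebra with $\AG\subseteq D\subseteq\cB(\HG)$, and let $\mathcal{J}$ be a proper ideal of $D$. Then there is a state $\psi$ on $\cB(\HG)$ with $\psi(\mathcal{J})=0$ and $\psi(P)=1$.
\end{proposition}

\begin{proof}
There is a tuple $t\notin\overline{\RG}$ with $0<t_s<q_s$ for all $s$. This is clear if all $q_s$ are finite. If $q_s=\infty$, it is enough to make $t_st_{s'}>1$ for a $\Gamma^c$-neighbour $s'$ of $s$. It follows that $\Gamma(\theta t)=\infty$ for some $0<\theta<1$.

Fix a total order on $V\Gamma$. Partition $W_\Gamma\setminus\{e\}$ into classes according to the number of occurrences of each letter and the least element of $\Fin$. There are at most $\#V\Gamma\,(n+1)^{\#V\Gamma}$ classes of words of length $n$. Since $\Gamma(\theta t)=\infty$, the numbers $t(\mathcal{C}):=\sum_{\mathbf{x}\in\mathcal{C}}t_{\mathbf{x}}$ are unbounded as $\mathcal{C}$ ranges over the classes. By Lemma \ref{Words}(2), $\sum_{\mathbf{x}\in\mathcal{C}}Q_{\mathbf{x}}\leq1$.

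For each vertex $s$ fix an admissible family $(b_{s,i})_i$ with $\sum_ib_{s,i}b_{s,i}^{\ast}\geq t_s1$, and a covering walk $\mathbf{g}_s$ from a $\Gamma^c$-neighbour of $s$ to $w$. Let $\mathcal{C}$ be a class with least final letter $s$, and let $\mathbf{x}\in\mathcal{C}$. By Lemma \ref{Words}(3), $\mathbf{xg}_s$ is reduced and $\Fin(\mathbf{xg}_s)=\{w\}$. Let $b_{\mathbf{x},I}$ run through all products of members of the chosen families along this word. Summing over the innermost index first, we find $\sum_Ib_{\mathbf{x},I}b_{\mathbf{x},I}^{\ast}\geq t_{\mathbf{x}}t_{\mathbf{g}_s}1$. On the other hand, $\sum_I|b_{\mathbf{x},I}\Omega\rangle\langle b_{\mathbf{x},I}\Omega|$ is a tensor product of positive contractions. So \eqref{eq:Creation} gives $\sum_Ib_{\mathbf{x},I}Q_w^\perp b_{\mathbf{x},I}^{\ast}\leq Q_{\mathbf{x}}$.

Let $\psi_0$ be a state on $\cB(\HG)$ vanishing on $\mathcal{J}$. The positive functional
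\[
\psi_{\mathcal{C}}:=\sum_{\mathbf{x}\in\mathcal{C}}\sum_I\psi_0(b_{\mathbf{x},I}\,\cdot\,b_{\mathbf{x},I}^{\ast})
\]
vanishes on $\mathcal{J}$ and satisfies $\psi_{\mathcal{C}}(Q_w^\perp)\leq1$ and $\psi_{\mathcal{C}}(1)\geq t(\mathcal{C})\min_st_{\mathbf{g}_s}$. Normalize these functionals and take a weak$^{\ast}$ cluster point $\psi$ along a sequence of classes with $t(\mathcal{C})\to\infty$. Then $\psi(\mathcal{J})=0$ and $\psi(P)\geq\psi(Q_w)=1$.
\end{proof}

\begin{proposition}\label{Detect}
Let $\psi$ be a state on $\cB(\HG)$ with $\psi(P)=1$. If $x\in\Amb$ is positive and $\psi(b^{\ast}xb)=0$ for all $b\in\AG$, then $x$ is compact.
\end{proposition}

\begin{proof}
Let $\varepsilon>0$. Choose $N\geq1$, finite sets $F_s\subseteq\cB(\cH_s)$, and a linear combination $y$ of products of at most $N$ operators from $\bigcup_s\lambda_s(F_s)$, such that $\|x-y\|<\varepsilon$. For $0\leq j\leq N$ let $E_s^j\subseteq\cH_s$ be the span of the vectors $c_1^{\ast}\cdots c_i^{\ast}\xi_s$ with $0\leq i\leq j$ and $c_1,\dots,c_i\in F_s$. These spaces are finite-dimensional, and for $j\geq1$,
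\begin{equation}\label{eq:Filtration}
F_s\,(E_s^j)^\perp\subseteq(E_s^{j-1})^\perp\subseteq\cH_s^\circ.
\end{equation}

Fix a vertex $\sigma$. If $\sigma\in\Fin(\mathbf{x})$, let $\mathbf{x}_\sigma$ be the set consisting of the maximal position labelled $\sigma$ and all positions below it. Let $\cG_\sigma^j$ be the linear span of those elementary tensors in the spaces $\cH_{\mathbf{x}}^\circ$ with $\sigma\in\Fin(\mathbf{x})$ for which at least one of the following holds:
\begin{itemize}
\item[(a)] $\mathbf{x}_\sigma$ has more than $j$ elements;
\item[(b)] the leg at some position in $\mathbf{x}_\sigma$, say with label $s$, is orthogonal to $E_s^j$.
\end{itemize}
These spaces decrease in $j$. Choose a covering walk $\mathbf{g}$ from a $\Gamma^c$-neighbour of $\sigma$ to $v$, and a unit vector $\gamma\in\cH_{\mathbf{g}}^\circ$. By Lemma \ref{Words}(3), $\eta\mapsto\eta\otimes\gamma$ maps $\cG_\sigma^0$ isometrically into $\cF$.

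\medskip

\emph{Claim}. For $1\leq j\leq N$, $c\in F_s$ and $\eta\in\cG_\sigma^j$, we have $\lambda_s(c)\eta\in\cG_\sigma^{j-1}$ and $\lambda_s(c)\ell(\eta\otimes\gamma)=\ell((\lambda_s(c)\eta)\otimes\gamma)$.

\emph{Proof of the claim}. Let $\eta\in\cH_{\mathbf{x}}^\circ$ be one of the spanning tensors. Then $\lambda_s(c)\eta$ is a linear combination of $\eta$ and of tensors obtained from it by adding, changing or deleting a leg at a minimal position. In case (a), the top of $\mathbf{x}_\sigma$ is not minimal. So it survives, and at most one position below it is lost. In case (b), \eqref{eq:Filtration} shows that the distinguished leg is not deleted and that it satisfies (b) for $j-1$ afterwards. The top of $\mathbf{x}_\sigma$ either carries that leg or is not minimal, so it again survives. This proves the first assertion. For the second, let $v\notin\In(\mathbf{u})$. By Lemma \ref{Words}(3), $\In(\mathbf{xgu})=\In(\mathbf{x})$, so on $\cH_{\mathbf{x}}^\circ\otimes\cH_{\mathbf{g}}^\circ\otimes\cH_{\mathbf{u}}^\circ$ the operator $\lambda_s(c)$ acts through the first factor. This proves the claim.

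\medskip

Let $\eta\in\cG_\sigma^N$. By the claim, $y\ell(\eta\otimes\gamma)=\ell(y\eta\otimes\gamma)$. For $n$ large, Lemma \ref{Marker} shows that $V:=\ell(\eta\otimes\gamma)g_nP$ satisfies
\[
V^{\ast}V=\|\eta\|^2P,\qquad V^{\ast}yV=\langle\eta,y\eta\rangle P.
\]
The operator $V$ belongs to $\ell(\cF)$, hence to the closure of $\AG P$. As $\psi(P)=1$, the hypothesis gives $\psi(V^{\ast}xV)=0$. Thus $|\langle\eta,y\eta\rangle|\leq\varepsilon\|\eta\|^2$, and $\|x^{1/2}\eta\|^2\leq2\varepsilon\|\eta\|^2$.

Finally, use $\cH_s^\circ=(E_s^N\ominus\C\xi_s)\oplus(E_s^N)^\perp$ to split each $\cH_{\mathbf{x}}^\circ$ into $2^{|\mathbf{x}|}$ orthogonal pieces. The sets $\mathbf{x}_\sigma$, $\sigma\in\Fin(\mathbf{x})$, cover all positions. So a piece lies in the closure of some $\cG_\sigma^N$ as soon as $|\mathbf{x}|>N\,\#V\Gamma$ or one of its factors is of the form $(E_s^N)^\perp$. The remaining pieces span a finite-dimensional space. Its orthogonal complement is an orthogonal sum of $\#V\Gamma$ subspaces, on each of which $x^{1/2}$ has norm at most $\sqrt{2\varepsilon}$. The essential norm of $x^{1/2}$ is therefore at most $\#V\Gamma\sqrt{2\varepsilon}$, and $\varepsilon$ was arbitrary.
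\end{proof}

\begin{theorem}\label{Ideals}
Let $\Gamma$ be irreducible, let $(\mathbf{A},\Gamma)$ be non-dihedral, and suppose that $q\notin\overline{\RG}$. If $D$ is a C$^{\ast}$-algebra with $\AG\subseteq D\subseteq\Amb$, then every proper ideal of $D$ is contained in $\cK(\HG)$. In particular, every non-compact positive element of $\AG$, such as $h$, is full.
\end{theorem}

\begin{proof}
Apply Proposition \ref{Detect} to the state from Proposition \ref{State} and to the positive elements of the ideal.
\end{proof}

\section{Applications to Graph Product C$^{\ast}$-Algebras}

\subsection{Finite-Dimensional Representations and Compact Operators}

In this subsection $\Gamma$ is any finite graph. We first construct an intertwiner, which is a version of the eigenvectors in \cite{RaumSkalski, CharlesworthJekel}.

Suppose that an atom $z_s$ is given at each vertex, and put $t_s:=\kappa(z_s)$. In the notation of Subsection \ref{subsec:Atoms}, let $K_s\subseteq L$ be the span of $e_1,\dots,e_m$. Let $B_s$ be the C$^{\ast}$-algebra of those $b\in A_s$ for which $K_s\otimes\C^m$ is a reducing subspace, and write $\pi_s(b)\otimes1$ for the restriction of $b$ to it. If $z_s$ is faithful, then $B_s=A_s$. Define $\beta_s\colon\cH_s\to\cB(K_s)$ by $\beta_s(e_j\otimes f_k):=\mu_k^{-1/2}e_{jk}$, and by zero on the orthogonal complement of $K_s\otimes\C^m$. Then
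\begin{equation}\label{eq:Beta}
\beta_s(\xi_s)=1,\qquad\beta_s(b\eta)=\pi_s(b)\beta_s(\eta),\qquad\sum_i\beta_s(\eta_i)\beta_s(\eta_i)^{\ast}=t_s1
\end{equation}
for $b\in B_s$, $\eta\in\cH_s$ and every orthonormal basis $(\eta_i)$ of $\cH_s^\circ$. Indeed, the corresponding sum over an orthonormal basis of $\cH_s$ does not depend on the basis and equals $\sum_{j,k}\mu_k^{-1}e_{jj}=(1+t_s)1$.

Regard the $\cB(K_s)$ as commuting algebras on $K:=\bigotimes_sK_s$. On the algebraic sum of the spaces $\cH_{\mathbf{w}}^\circ$ define
\[
\beta(\Omega):=1,\qquad\beta(\eta_1\otimes\dots\otimes\eta_n):=\beta_{s_1}(\eta_1)\cdots\beta_{s_n}(\eta_n),
\]
and let $D_\theta$ be multiplication by $\theta^{|\mathbf{w}|}$ on $\cH_{\mathbf{w}}^\circ$. By \eqref{eq:Beta}, $\beta(\lambda_s(b)\eta)=\pi_s(b)\beta(\eta)$ for $b\in B_s$, and the sum of $\beta(\eta)\beta(\eta)^{\ast}$ over an orthonormal basis of $\cH_{\mathbf{w}}^\circ$ is $t_{\mathbf{w}}1$. If $\theta>0$ and $\Gamma(\theta^2t)<\infty$, we therefore obtain a bounded operator
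\begin{equation}\label{eq:Y}
Y_\theta\colon\HG\otimes K\to K,\quad Y_\theta(\eta\otimes\zeta):=\beta(D_\theta\eta)\zeta,\qquad\text{with }Y_\theta Y_\theta^{\ast}=\Gamma(\theta^2t)1.
\end{equation}

\begin{proposition}\label{FiniteDim}
If $q\in\overline{\RG}$, then $\AG$ has a unital finite-dimensional representation. More precisely, if the $z_s$ are faithful atoms with $\kappa(z_s)=q_s$, then the $\pi_s$ extend to a representation of $\AG$ on $K$.
\end{proposition}

\begin{proof}
We have $\Gamma(\theta^2q)<\infty$ for all $0<\theta<1$. Let $x\in\AG$ be a non-commutative polynomial in elements of the vertex algebras, and let $\pi(x)$ be the same polynomial in their images under the $\pi_s$. Each $b\in A_s$ acts on $\HG$ as a sum $b_{-1}+b_0+b_1$ of bounded operators, where $b_i$ changes word length by $i$. So $D_\theta^{-1}bD_\theta=\theta b_{-1}+b_0+\theta^{-1}b_1$. It follows that $x_\theta:=D_\theta^{-1}xD_\theta$ is bounded and tends to $x$ in norm as $\theta\to1$. By construction, $\pi(x)Y_\theta=Y_\theta(x_\theta\otimes1)$. As $Y_\theta$ is a non-zero multiple of a co-isometry, $\|\pi(x)\|\leq\|x_\theta\|$. Hence $\|\pi(x)\|\leq\|x\|$.
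\end{proof}

The counting argument in the first half of the next proof extends the one used in \cite[Subsection 3.2]{Klisse} for finite-dimensional vertex algebras.

\begin{proposition}\label{Compacts}
One has $\AG\cap\cK(\HG)\neq0$ if and only if $r\in\RG$.
\end{proposition}

\begin{proof}
For the ``only if'' direction, let $p\in\AG$ be a non-zero projection of finite rank. Choose $x_1,\dots,x_n\in p\AG$ such that $(x_k\Omega)_k$ is an orthonormal basis of $p\HG$. The compression of $\sum_kx_k^{\ast}x_k$ to $\cH_s$ is a finite rank element of $A_s$, so it is supported under a finite sum $z_s$ of compact atoms. Then $\rho_s(z_s^\perp)x_k\Omega=x_kz_s^\perp\xi_s=0$ for all $k$, that is, $\rho_s(z_s)p=p$. In particular $z_s\neq0$ and $r_s<\infty$.

The algebra $N_s:=A_s'z_s+\C1$ is finite-dimensional, and $\xi_s$ is separating for it. Choose $b_{s,i}\in N_s$ such that $\xi_s$ and the vectors $b_{s,i}\xi_s$ form an orthonormal basis of $N_s\xi_s$. The sum $1+\sum_ib_{s,i}b_{s,i}^{\ast}$ can be computed from any orthonormal basis. Using the elements $\mu_k^{-1/2}(1\otimes f_{jk})$, we see that it equals $1+\kappa(z)$ under each atom $z\leq z_s$. Hence $\sum_i\rho_s(b_{s,i}b_{s,i}^{\ast})p\geq r_sp$.

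For each $\mathbf{w}\in W_\Gamma$ fix a reduced expression, and let $b_{\mathbf{w},I}$ run through the products of the operators $\rho_s(b_{s,i})$ along it. These products commute with $\AG$, and the vectors $b_{\mathbf{w},I}\Omega$ are orthonormal as $\mathbf{w}$ and $I$ vary. Therefore
\[
r_{\mathbf{w}}\Tr(p)\leq\sum_I\Tr(b_{\mathbf{w},I}b_{\mathbf{w},I}^{\ast}p)=\sum_I\|b_{\mathbf{w},I}p\|_2^2=\sum_{I,k}\|x_kb_{\mathbf{w},I}\Omega\|^2.
\]
Summing over $\mathbf{w}$ gives $\Gamma(r)\Tr(p)\leq\sum_k\|x_k\|_2^2<\infty$.

For the ``if'' direction, choose compact atoms $z_s$ with $\kappa(z_s)=r_s$, and use the notation from the beginning of this subsection. The finite-dimensional algebra $F_s:=\cB(K_s)\otimes1+\C1$ is contained in $B_s$. Let $\mathcal{X}=\HG\otimes\overline{K}$ be the Hilbert space of operators $Z\colon K\to\HG$. For $b\in F_s$ define $\partial_b\in\AG\otimes\cB(\overline{K})$ by
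\[
\partial_bZ:=bZ-Z\pi_s(b).
\]
Put $\Delta:=\sum\partial_b^{\ast}\partial_b$, where $b$ runs through a linear basis of each $F_s$. For $0\neq\zeta\in K$, the adjoint of the non-zero operator $\eta\mapsto Y_1(\eta\otimes\zeta)$ from \eqref{eq:Y} lies in $\ker(\Delta)$. We show that $\Delta$ is invertible modulo compact operators. The projection onto $\ker(\Delta)$ is then a non-zero finite rank element of $\AG\otimes\cB(\overline{K})$, and its matrix entries are compact elements of $\AG$.

Let $\mathcal{L}$ be the algebraic left ideal of $\cB(\mathcal{X})$ generated by the $\partial_b$. For $X\in\mathcal{L}$, the operator $X^{\ast}X$ is dominated by a multiple of $\Delta$. So it suffices to find a Fredholm operator in $\mathcal{L}$. Choose $c_{s,i}\in F_s$ such that $\xi_s$ and the vectors $c_{s,i}\xi_s$ form an orthonormal basis of $F_s\xi_s$, and put
\[
G_s:=Q_s^\perp+\sum_ic_{s,i}Q_s^\perp c_{s,i}^{\ast},\qquad U_sZ:=\sum_ic_{s,i}Q_s^\perp Z\pi_s(c_{s,i})^{\ast}.
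\]
Here $G_s$ is the image under $\lambda_s$ of the projection onto $F_s\xi_s\supseteq K_s\otimes\C^m$. It thus dominates the unit $1_s$ of $\cB(K_s)\otimes1$, and $G_s^\perp Z=-G_s^\perp\partial_{1_s}Z$. The identity
\[
Q_sZ-U_sZ=G_s^\perp Z+\sum_ic_{s,i}Q_s^\perp\,\partial_{c_{s,i}^{\ast}}Z
\]
now shows that $Q_s-U_s\in\mathcal{L}$. Order the vertices, let $\widetilde{Q}_s\leq Q_s$ be the sum of those $p_{\mathbf{w}}$ for which $s$ is the least element of $\In(\mathbf{w})$, and put $U:=\sum_s\widetilde{Q}_sU_s$. Then $1-p_e-U=\sum_s\widetilde{Q}_s(Q_s-U_s)\in\mathcal{L}$, and $p_e$ has finite rank on $\mathcal{X}$.

It remains to see that $1-U$ is invertible. If $|\mathbf{w}|<n$, then $p_{\mathbf{w}}U^n=0$. Otherwise, removing the least initial letter $n$ times gives a factorization $\mathbf{w}=\mathbf{xu}$ with $\mathbf{x}=s_1\cdots s_n$, and
\[
p_{\mathbf{w}}U^nZ=U_{s_1}\cdots U_{s_n}p_{\mathbf{u}}Z=\sum_I\eta_I\otimes p_{\mathbf{u}}Z\beta(\eta_I)^{\ast},
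\]
where the vectors $\eta_I:=c_{s_1,i_1}\xi_{s_1}\otimes\dots\otimes c_{s_n,i_n}\xi_{s_n}$ are orthonormal. Hence $\|p_{\mathbf{w}}U^nZ\|_2^2\leq\dim(K)\,r_{\mathbf{x}}\|p_{\mathbf{u}}Z\|_2^2$. Since the pair $(\mathbf{x},\mathbf{u})$ determines $\mathbf{w}$,
\[
\|U^n\|^2\leq\dim(K)\sum_{|\mathbf{x}|=n}r_{\mathbf{x}}\longrightarrow0.
\]
So $U$ has spectral radius less than one.
\end{proof}

\subsection{Simplicity and Selflessness}

\begin{theorem}\label{Main}
Let $\Gamma$ be a finite irreducible graph, and let $A_s\neq\C$, $s\in V\Gamma$, be unital C$^{\ast}$-algebras with GNS-faithful states $\omega_s$. The following are equivalent:
\begin{enumerate}
\item $(\AG,\oG)$ is completely selfless.
\item $\AG$ is simple.
\item $\AG$ has no non-zero finite-dimensional representation, and $\AG\cap\cK(\HG)=0$.
\item $q\notin\overline{\RG}$, and $r\notin\RG$.
\end{enumerate}
If all $\omega_s$ are faithful, the second condition in \textup{(3)} and in \textup{(4)} can be omitted.
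\end{theorem}

\begin{proof}
By Theorem \ref{Quoted}(1), (1) implies (2). Since $\AG$ is unital and $\HG=\overline{\AG\Omega}$ is infinite-dimensional, (2) implies (3). By Propositions \ref{FiniteDim} and \ref{Compacts}, (3) implies (4).

Assume (4). We first exclude the dihedral case. There $\RG=\{t\mid t_1t_2<1\}$, and each vertex algebra is either $\C^2$, with $q_s=r_s\leq1$, or $M_2(\C)$ with a pure state, with $r_s=0$. If both are $\C^2$, then $q\in\overline{\RG}$; otherwise $r\in\RG$. Both contradict (4).

Theorem \ref{Ideals} and Proposition \ref{Compacts} now show that $\AG$ is simple, so every non-zero positive element is full. If all $\omega_s$ are tracial, then (1) follows from Theorem \ref{Regularity}(1). Otherwise $\AG$ is purely infinite by Theorem \ref{Regularity}(2), and (1) follows from Theorem \ref{Quoted}(2).

If all states are faithful, then $r\geq q$, so $q\notin\overline{\RG}$ implies $r\notin\RG$. Together with Proposition \ref{FiniteDim}, this proves the last assertion.
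\end{proof}

\begin{corollary}\label{Dichotomy}
In the setting of Theorem \ref{Main}, suppose that $\AG$ is simple. If all $\omega_s$ are tracial, then $\AG$ has a unique tracial state, strict comparison and stable rank one. Otherwise $\AG$ is purely infinite.
\end{corollary}

\begin{proof}
The first case follows from Theorems \ref{Main} and \ref{Quoted}(1). The second was established in the preceding proof.
\end{proof}

\begin{example}
\textbf{(1)} If a single vertex algebra is simple and infinite-dimensional, or generates a diffuse von Neumann algebra, then $q_s=r_s=\infty$ at that vertex. Every irreducible graph product containing it is therefore completely selfless, whatever the other vertices are.

\textbf{(2)} A free product of two algebras with faithful states is simple if and only if $q_1q_2>1$. For finite-dimensional algebras this says that $\kappa(z_1)\kappa(z_2)>1$ for each pair of matrix summands. The inequality is automatic if both summands have size at least two. If one has size one and weight $\alpha$, and the other has weights $\mu_1,\dots,\mu_m$, it reads $(1-\alpha)^{-1}<\sum_k\mu_k^{-1}$. This proves \cite[Conjecture 7.3]{Dykema}.

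\textbf{(3)} The Hecke C$^{\ast}$-algebra of an irreducible right-angled Coxeter system of finite rank at least two, with parameters $(\tau_s)_s$, is a graph product of copies of $\C^2$ with $q_s=\min\{\tau_s,\tau_s^{-1}\}$. Theorem \ref{Main} recovers the simplicity criterion of \cite{KlisseHecke}, and shows that all the simple algebras in this class are completely selfless. For graphs without edges the latter is due to \cite{KlissePagliero}.
\end{example}

\begin{remark}
The earlier hypotheses give lower bounds for our invariants. If $a\in A_s^\circ$ satisfies $aa^{\ast}\geq t_s\,\omega_s(a^{\ast}a)1>0$, as in \cite[Theorem E]{Klisse}, then \eqref{eq:Beta} gives $q_s\geq t_s$. Suppose next that $u\in A_s^\circ$ is a unitary in the centralizer, as in \cite{FKOP}. An atom with $\kappa(z)<1$ would have $m=1$ and $\mu_1>1/2$. As $u$ commutes with the density, this would give $|\omega_s(u)|\geq2\mu_1-1>0$. Hence $q_s,r_s\geq1$. If this holds at every vertex and $\#V\Gamma\geq3$, then (4) follows from the exponential growth of $W_\Gamma$. Avitzour's condition gives in addition $q_s\geq2$ at one of the two vertices, so (4) holds again. Finally, a Haar unitary in the centralizer, as in \cite{KlissePagliero}, excludes atoms altogether.
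\end{remark}

\subsection{Trace-Uniqueness and the Ambient Algebra}

\begin{theorem}\label{Traces}
Let $\Gamma$ be irreducible and $(\mathbf{A},\Gamma)$ non-dihedral. Then $q\notin\overline{\RG}$ if and only if $\AG$ has no tracial state different from $\oG$.
\end{theorem}

\begin{proof}
If $q\in\overline{\RG}$, Proposition \ref{FiniteDim} provides a tracial state with finite-dimensional GNS space, and this state is not $\oG$.

Let $q\notin\overline{\RG}$. If all $\omega_s$ are tracial, they are faithful, and Theorem \ref{Main} and Corollary \ref{Dichotomy} apply. Otherwise, choose non-zero positive elements $b_1,b_2$ of one vertex algebra with $b_1b_2=0$. They are not compact on $\HG$, because each $\lambda_s$ has infinite multiplicity. By Theorems \ref{Ideals} and \ref{Regularity}(2), there are $x_i\in\AG$ with $x_i^{\ast}b_ix_i=1$. The elements $b_i^{1/2}x_i$ are isometries with orthogonal ranges, so $\AG$ has no tracial state.
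\end{proof}

About the ideal $\mathfrak{I}(\mathbf{A},\Gamma)$ of \cite[Subsection 2.6]{Klisse} we only need that it contains $\cK(\HG)$, and that it does not contain the unit when $W_\Gamma$ is infinite.

\begin{theorem}\label{Ambient}
Let $\Gamma$ be irreducible and $(\mathbf{A},\Gamma)$ non-dihedral. Then $\mathfrak{I}(\mathbf{A},\Gamma)=\cK(\HG)$, and $\Amb/\cK(\HG)$ is simple and purely infinite. If $q\notin\overline{\RG}$, then every C$^{\ast}$-subalgebra of this quotient which contains the image of $\AG$ is simple.
\end{theorem}

\begin{proof}
The algebra $\Amb$ is itself the graph product of the algebras $A_s+\cK(\cH_s)$ with the vector states of $\xi_s$, on the same Fock space. These algebras act irreducibly and $\dim\cH_s\geq2$. So they have no faithful atoms, and their states are not tracial. Apply Theorems \ref{Ideals} and \ref{Regularity}(2) to this graph product. They show that every proper ideal of $\Amb$ lies in $\cK(\HG)$, and that every non-compact positive $a\in\Amb$ satisfies $x^{\ast}ax=1$ for some $x\in\Amb$. The quotient is not $\C$, because $Q_s$ and $Q_s^\perp$ have infinite rank. This proves the first statement. The second is Theorem \ref{Ideals} for the original family.
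\end{proof}

\subsection{Infinite Graphs}\label{subsec:Infinite}

The definition of $\AG$ makes sense for infinite graphs. In this case the obstruction coming from compact operators disappears.

\begin{theorem}\label{Infinite}
Let $\Gamma$ be an infinite graph with connected complement, and let $A_s\neq\C$ be unital C$^{\ast}$-algebras with GNS-faithful states. Then $\AG$ is simple if and only if $(\AG,\oG)$ is completely selfless, if and only if $q|_{\Lambda_0}\notin\overline{\mathcal{R}(\Lambda_0)}$ for some finite induced subgraph $\Lambda_0$.
\end{theorem}

\begin{proof}
For induced subgraphs $\Lambda\subseteq\Lambda'$ we have $\cH_{\Lambda'}\cong\cH_\Lambda\otimes\cG$, where $\cG$ is the sum of the spaces $\cH_{\mathbf{u}}^\circ$ with $\mathbf{u}\in W_{\Lambda'}$ and $\In(\mathbf{u})\cap V\Lambda=\emptyset$. The algebra $\mathbf{A}_\Lambda$ embeds into $\mathbf{A}_{\Lambda'}$ by $x\mapsto x\otimes1$. The finite irreducible induced subgraphs $\Lambda$ with at least three vertices form a directed family, and the union of the corresponding algebras $\mathbf{A}_\Lambda$ is dense in $\AG$.

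Suppose that there is no $\Lambda_0$ as in the statement. Fix a faithful atom with $\kappa(z_s)=q_s$ at every vertex. The representations from Proposition \ref{FiniteDim} combine to a unital representation of $\AG$ on an infinite tensor product of the spaces $K_s$. In it all vertex algebras commute with each other. It is therefore not faithful, and $\AG$ is not simple.

Suppose now that $\Lambda_0$ exists. Then $q|_\Lambda\notin\overline{\mathcal{R}(\Lambda)}$ for all $\Lambda\supseteq\Lambda_0$ in our family. If all states are tracial, Theorems \ref{Ideals} and \ref{Regularity}(1) provide a sequence $(T_n)$ for each such $\Lambda$, with $\|T_n\|\to1$. From the operators $T_n\otimes1$ we obtain a net, indexed by tolerances and finite subsets of $\bigcup_\Lambda\mathbf{A}_\Lambda$, to which Theorem \ref{Quoted}(3) applies.

If some state is not tracial, let $a\in\AG$ be non-zero and positive. Choose $\Lambda\supseteq\Lambda_0$, a positive $b\in\mathbf{A}_\Lambda$ and $\varepsilon>0$ with $\|a-b\|<\varepsilon<\|b\|$. Then $0\neq(b-\varepsilon)_+=y^{\ast}ay$ for some $y\in\AG$. Take $\Lambda'\supsetneq\Lambda$ in our family containing a non-tracial vertex. The space $\cG$ is infinite-dimensional, since $\Lambda'$ has arbitrarily long walks starting outside $\Lambda$. So $(b-\varepsilon)_+$ is not compact on $\cH_{\Lambda'}$, and Theorems \ref{Ideals} and \ref{Regularity}(2) give $x$ with $x^{\ast}y^{\ast}ayx=1$. Thus $\AG$ is simple and purely infinite, and Theorem \ref{Quoted}(2) applies.

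In both cases $(\AG,\oG)$ is completely selfless, and this implies simplicity by Theorem \ref{Quoted}(1).
\end{proof}

\end{document}
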